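\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\T}{\mathcal T}
\newcommand{\eL}{\mathcal L}
\newcommand{\mS}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ft}{\mathfrak t}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\BA}{\mathbf{Bad}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{\sc Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Real-translation Lagrange equality spectra]{Simultaneous Lagrange equality spectra for real translations and stable multiple intersections of Gauss--Cantor sets}
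\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be the Lagrange constant and $D(t)$ the Hausdorff dimension of $\{k<t\}$. For all real $s_1,\dots,s_n$ with irrational differences and all $t_1,\dots,t_n\ge6$, we prove that the equations $k(x+s_i)=t_i$ have a solution set of dimension at least $1-\sum_i(1-D(t_i))$ whenever this number is positive. For almost every choice of translations the bound is exact, and there is no solution when it is negative.

Consequently, the Lagrange equality spectrum of every finite set of real translations contains a half-line. For almost every set of $n\ge7$ translations it \emph{is} a half-line, whose endpoint solves $D(t)=1-1/n$. The main step is that any $n$ Gauss--Cantor sets whose dimensions add up to more than $n-1$ have a common intersection that is stable under M\"obius motions.
\end{abstract}

\maketitle
\tableofcontents

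\section{Introduction}
For $x\in\RR$, let $k(x):=\limsup_{q\to\infty}(q\|qx\|)^{-1}$ be the Lagrange constant, and put $D(t):=\dim_H\{x:k(x)<t\}$. The function $D$ is continuous, vanishes for $t\le3$, and tends to $1$ at infinity \cite{Mor18}. For a finite set $S\subset\RR$, define
\[E_S(t):=\{x:k(x+s)=t\text{ for all }s\in S\},\qquad \eL_S:=\{t\in\RR:E_S(t)\ne\emptyset\}.\]
Tseng \cite{Ts26b} asked for the size of such equality sets and for the structure of the \emph{Lagrange equality spectrum} $\eL_S$. He treated $S\subset\frac1Q\ZZ$, proving among other things that $\eL_S\supset[4\sqrt2\,Q,\infty)$. His method carries rational approximations of $x$ to rational approximations of $x+s$, which is impossible for irrational $s$. We show that the irrational case is governed by the addition of codimensions, all the way to the point where the solutions disappear.

\begin{theo}\label{thm:main}
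Let $s_1,\dots,s_n\in\RR$ satisfy $s_i-s_j\notin\QQ$ for $i\ne j$. Let $I$ be a nonempty open interval, $t_1,\dots,t_n\in\RR$, and $\alpha:=1-\sum_i(1-D(t_i))$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha>0$, then $\dim_H\{x\in I:k(x+s_i)<t_i\text{ for all }i\}\ge\alpha$.
\item If also $t_i\ge6$ for all $i$, then $\dim_H\{x\in I:k(x+s_i)=t_i\text{ for all }i\}\ge\alpha$.
\item For almost every $(s_i)$ and all $(t_i)$, the set $\{x:k(x+s_i)\le t_i\text{ for all }i\}$ has dimension at most $\alpha$ if $\alpha\ge0$ and is empty if $\alpha<0$.
\end{enumerate}
Moreover, (i) and (ii) hold with $g_ix$ in place of $x+s_i$, for any $g_i\in\PSL(2,\RR)$ such that $g_ig_j^{-1}\notin\PGL(2,\QQ)$ for $i\neq j$.
\end{theo}
\begin{proof}
Apply Propositions~\ref{prop:lower} and~\ref{prop:upper}.
\end{proof}

Let $C_M$ be the set of numbers in $[0,1]$ with partial quotients at most $M$. We have $D(6)\le\dim_HC_5<0.84$ \cite{Jen04}, and $D$ is strictly increasing on $[6,\infty)$ \cite{MV23}. Thus for $n\ge7$ the equation $D(t)=1-1/n$ has a unique solution $\Ft(n)$, and $\Ft(n)>6$. Hensley's formula $1-\dim_HC_M\sim6/(\pi^2M)$ \cite{Hen92} gives $\Ft(n)\sim6n/\pi^2$.

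\begin{theo}\label{thm:ray}
\begin{enumerate}[label=(\roman*)]
\item For every finite $S\subset\RR$, the spectrum $\eL_S$ contains a half-line. More precisely, let $S\subset\bigcup_{i=1}^n(s_i+Q_i^{-1}\ZZ)$, where the $Q_i$ are positive integers and the $s_i$ have irrational differences. For $t\ge6\max Q_i$ and every nonempty open interval $I$,
\[\dim_H(E_S(t)\cap I)\ge1-\sum_i\bigl(1-D(t/Q_i)\bigr).\]
\item If $S$ consists of $n\ge7$ numbers with irrational differences, then $(\Ft(n),\infty)\subset\eL_S$. For almost every such $S$, also $\eL_S\subset[\Ft(n),\infty)$.
\end{enumerate}
\end{theo}
\begin{proof}
For (i), apply Proposition~\ref{prop:lower} with $g_ix=Q_i(x+s_i)$ and $t_i=t/Q_i$. For (ii), apply Theorem~\ref{thm:main}.
\end{proof}

Theorem~\ref{thm:baddelta} gives the counterpart for $\delta$-badly approximable numbers. All these results rest on a theorem about the Gauss--Cantor sets defined in Section~\ref{subsec:prelim}.

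\begin{theo}\label{thm:stable}
Let $n\ge2$, and let $K_1,\dots,K_n$ be Gauss--Cantor sets with $\sum_i\dim_HK_i>n-1$. Then $\bigcap_ig_iK_i\ne\emptyset$ for all $(g_i)$ in a nonempty open subset of $\PSL(2,\RR)^n$. Moreover, for any nonzero reals $\lambda_i$, the set of $(s_i)\in\RR^n$ with $\bigcap_i(\lambda_iK_i+s_i)\ne\emptyset$ has nonempty interior.
\end{theo}

Theorem~\ref{thm:stable} is proved in Section~\ref{subsec:insertion}. Its threshold is sharp, since the last set is null when the dimensions add up to less than $n-1$. For two Cantor sets, Moreira and Yoccoz \cite{MY01} reach the dimension threshold after perturbing the sets, which is not allowed here. Particular pairs of continued fraction sets have been treated by thickness, starting with Hall \cite{Hal47}, and by computer \cite{Yam26}. Results on multiple intersections use games or large thickness \cite{BFS19,FY22,Ts26a} and do not reach the dimension threshold.

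As in \cite{MY01}, we renormalize the relative position of the Cantor sets. We follow a finite weighted cloud of positions rather than a single one. A spectral estimate shows that a cloud of almost full dimension cannot die out (Section~\ref{sec:operator}). An entropy argument shows that a cloud which does not die out keeps almost full dimension (Sections~\ref{sec:proj} and~\ref{sec:entropy}). The two statements are combined by induction on time in Section~\ref{sec:stable}.

The combination of a closing lemma, a projection theorem, and a spectral gap comes from effective equidistribution \cite{BFLM11,LMW22,BH24}. Lemma~\ref{lemm:box} is an entropy form of the subcritical estimate of B\'enard and He \cite{BH24}. For $n\ge3$, subrepresentations obstruct the growth of dimension. Lindenstrauss, Mohammadi, and Yang \cite{LMY26} have sketched how to identify this obstruction for Lebesgue averages along horocycles and how to remove it using commutators. Proposition~\ref{prop:proj} and Section~\ref{subsec:comm} are analogues of those two steps. Our averages are over fractal sets that depend on the point and are not known in advance to be nonempty, so we prove what we need directly.

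\begin{rema}
We do not claim the upper bound in Theorem~\ref{thm:main} for every irrational translation, and we do not decide whether $\Ft(n)\in\eL_S$.
\end{rema}

\subsection{Preliminaries}\label{subsec:prelim}
The \emph{value} of a sequence of positive integers at position $j$ is $[a_j;a_{j+1},\dots]+[0;a_{j-1},\dots]$. By Perron's formula, $k(x)$ is the upper limit of the values of the expansion of $x$. An \emph{alphabet} $A$ is a finite prefix-free set of words of positive integers. Its \emph{Gauss--Cantor set} is $K(A):=\{[0;w_1,w_2,\dots]:w_j\in A\}$, and its \emph{height} is the largest value in a bi-infinite concatenation of its words. By \cite[Lemma~2]{Mor18}, $D(t)$ is the supremum of $\dim_HK(A)$ over alphabets of height less than $t$. In particular, these dimensions are dense in $[0,1]$.

Call $A$ \emph{uniform} if it has at least two words, all of the same even length. An alphabet of positive dimension can be replaced by a uniform alphabet of concatenations, all ending in the same digit, with arbitrarily small loss of dimension. Indeed, in a high power of $A$ one keeps the words of the length that contributes most to the partition sum, and appends one fixed word to them all; see \cite[Lemma~2.7]{Ts26b}.

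Put $G:=\PSL(2,\RR)$, $\Gamma:=\PSL(2,\ZZ)$, and $o:=\sqrt{-1}$. Let $M_a:=\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$ and $M_{a_1\cdots a_j}:=M_{a_1}\cdots M_{a_j}$. For uniform $A$, let $\Gamma_A\subset\Gamma$ be the monoid generated by the $M_w$, $w\in A$. For $\gamma\in\Gamma_A$ put $\rho(\gamma):=\gamma'(0)$. Then $\gamma'\asymp\rho(\gamma)\asymp\|\gamma\|^{-2}$ on $[0,1]$, and $\gamma o$ is at bounded hyperbolic distance from $\gamma(0)+\rho(\gamma)o$. The set $K(A)$ is Ahlfors regular, say of dimension $d$ \cite{MU03}. Hence
\begin{equation}\label{eq:count}
\#\{\gamma\in\Gamma_A:\rho(\gamma)\asymp e^{-b},\ |\gamma(0)-x|\le r\}\ll(re^b)^d\qquad(r\ge e^{-b}).
\end{equation}
The same holds for the transposes $\gamma^{\mathsf T}$, which correspond to reversed words. With $\iota(y):=-1/y$, we have $\gamma^{-1}=\iota\gamma^{\mathsf T}\iota$.

\subsection{Configurations and renormalization}
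Let $n\ge2$, $m:=n-1$, and $N:=3m$. A \emph{configuration} is an element of the $N$-dimensional group $Z:=\{z\in G^n:z_1=1\}$, which we give a left-invariant metric. It is \emph{generic} if $z_iz_j^{-1}\notin\PGL(2,\QQ)$ for all $i\ne j$. The group $\Gamma^n$ acts on $Z$ on the right by
\[z^\gamma:=(\gamma_i^{-1}z_i\gamma_1)_i,\]
preserving volume and genericity. If $z^\gamma$ is bounded, then so is the hyperbolic distance from $z_i\gamma_1o$ to $\gamma_io$. Therefore, along any sequence of elements $\gamma$,
\begin{equation}\label{eq:limit}
z^\gamma\text{ bounded and }\gamma_io\to x_i\in\RR\text{ for all }i\quad\Longrightarrow\quad z_ix_1=x_i\text{ for all }i.
\end{equation}

Identify the Lie algebra $\g$ of $G$ with the vector fields $P(X)\partial_X$, $\deg P\le2$. The Lie algebra of $Z$ is $\g\otimes\RR^m$, where $\RR^m=\{v\in\RR^n:v_1=0\}$ is a ring under coordinatewise multiplication. If $\gamma_1\in\Gamma_A$, $x:=\gamma_1(0)$, and $\rho:=\rho(\gamma_1)$, then
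\begin{equation}\label{eq:pull}
(z\exp V)^\gamma=z^\gamma\exp(\gamma_1^*V),\qquad|\gamma_1^*V|\asymp\rho^{-1}|V(x)|+|V'(x)|+\rho|V''|,
\end{equation}
where $\gamma_1^*$ is the pullback of vector fields. The estimate holds because $\gamma_1$ is the composition of $y\mapsto x+\rho y$ with a bounded element of $G$.

\section{A weighted transfer operator}\label{sec:operator}
In Sections~\ref{sec:operator}--\ref{sec:stable} we fix uniform alphabets $A_1,\dots,A_n$ of dimensions $d_i$, and we put
\[\alpha:=1-\sum_i(1-d_i)>0,\qquad\kappa:=\alpha/12,\qquad\varepsilon:=\kappa/(4N),\qquad\Delta:=\prod_i\Gamma_{A_i}.\]
The parameter $b$ will be large. Implied constants and constants $C$ do not depend on $b$, while constants $C_b$ may.

\subsection{Weights}
Let $R$ be a large constant. Choose a smooth function $0\le\chi\le1$ on $Z$, equal to $1$ on the ball of radius $R$ about the identity and supported in the interior of a closed ball $Z_0$. A \emph{step} is an element of the finite set $\Delta_b:=\{\gamma\in\Delta:R^{-1}\le e^b\rho(\gamma_i)\le R\text{ for all }i\}$. Put $c_\gamma(z):=\chi(z)^2\chi(z^\gamma)^2$. Let $\psi(y):=1+e^{\alpha b/4}$ if $|y|\le e^{-b/4}$ and $\psi(y):=1$ otherwise. Define
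\begin{gather*}
w_\gamma^+(z):=\sum_{\tilde\gamma\in\Delta_b}c_{\tilde\gamma}(z)\,\psi\bigl(\tilde\gamma_1(0)-\gamma_1(0)\bigr),\qquad
w_\gamma^-(z):=\sum_{\tilde\gamma\in\Delta_b}c_{\tilde\gamma}(z^{\tilde\gamma^{-1}})\,\psi\bigl(\tilde\gamma_1^{\mathsf T}(0)-\gamma_1^{\mathsf T}(0)\bigr),\\
p_\gamma(z):=\frac{c_\gamma(z)}{1+w_\gamma^+(z)+w_\gamma^-(z^\gamma)},\qquad\T\varphi(z):=\sum_{\gamma\in\Delta_b}p_\gamma(z)\varphi(z^\gamma).
\end{gather*}
We call $p_\gamma(z)$ the weight of the step from $z$ to $z^\gamma$. A \emph{path} $\bg$ from $z$ is a sequence of steps, and its weight $p(z,\bg)$ is the product of their weights. The definition gives the following property.
\begin{itemize}
\item[(W)] The steps leaving a given point have total weight at most $1$. Those with $\gamma_1(0)$ in a given interval of length $e^{-b/4}$ have total weight at most $e^{-\alpha b/4}$. The same holds for the steps arriving at a given point, with $\gamma_1^{\mathsf T}(0)$ in place of $\gamma_1(0)$.
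\end{itemize}
For $V\ne0$, the set $\{x\in[0,1]:|V(x)|\le e^{-b/2}|V|\}$ is covered by $O(1)$ intervals of length $e^{-b/4}$. So (W) and \eqref{eq:pull} give, for $0<s\le\kappa$,
\begin{equation}\label{eq:moment}
\sum_\gamma p_\gamma(z)\Bigl(\frac{|V|}{|\gamma_1^*V|}\Bigr)^{2s}\ll e^{-sb}+e^{2sb-\alpha b/4}\ll e^{-sb}.
\end{equation}
The same holds for arriving steps and $(\gamma_1^{-1})^*$.

The next lemma is a Marstrand-type average over directions.

\begin{lemm}\label{lemm:growth}
If $R$ is large, there is $c_0\in(0,1)$, independent of $b$, such that $\int\T^j1\,dz\gg c_0^j$ for all $j\ge1$.
\end{lemm}
\begin{proof}
For $\xi\in[0,1]$ and $0\le l\le j$, let $\gamma_i^{(l)}$ be the shortest $\gamma\in\Gamma_{A_i}$ with $\xi\in\gamma[0,1]$ and $\rho(\gamma)\le e^{-lb}$. These elements are defined for $\xi$ in a set $E_i$ of measure $\gg e^{-(1-d_i)jb}$. Choose $\xi_i\in E_i$, $\xi_i^-\in[-2,-1]$, and $\tau_i\in[0,1]$ uniformly and independently. Define $h_i\in G$ by $h_i(0)=\xi_i$, $h_i(\infty)=\xi_i^-$, and $h_i'(0)=e^{-\tau_i}$. Haar measure has density $\asymp1$ in these coordinates.

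Let $a_t(y):=e^{-t}y$ and $h_i^{(l)}:=(\gamma_i^{(l)})^{-1}h_ia_{lb}$, with $\gamma_i^{(l)}$ taken at $\xi_i$. This map sends $0$ into $[0,1]$ and $\infty$ into $[-C,-1]$, and it has derivative $\asymp1$ at $0$. It is therefore bounded. For large $R$, the configurations $z^{(l)}:=(h_i^{(l)}(h_1^{(l)})^{-1})_i$ thus form a path on which $\chi=1$. Its steps do not depend on $\tau=(\tau_i)$.

We claim that each $w^\pm$ along this path has $\tau$-average $\ll e^{\alpha b}$. If $c_{\tilde\gamma}(z^{(l)})>0$, then the points $(h_i^{(l)})^{-1}\tilde\gamma_io$ are at bounded hyperbolic distance from each other. So the numbers $y_i:=(h_i^{(l)})^{-1}\tilde\gamma_i(0)$ satisfy $y_i-y_1=O(e^{-b})$. Now $y_i$ is $e^{\tau_i}$ times a number independent of $\tau$, and $|y_i|\asymp|\tilde\gamma_i(0)-h_i^{(l)}(0)|$. If $e^{-b}+\max|y_i|\asymp r$, the event therefore has probability $\ll(re^b)^{-m}$. By \eqref{eq:count}, all such $\tilde\gamma$ together contribute $\ll(re^b)^\alpha$. Sum over dyadic $r\ll1$, and separately over $r\ll e^{-b/4}$ for the large values of $\psi$. This proves the claim for $w^+$. Conjugating by $\iota$ proves it for $w^-$.

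By Jensen's inequality, the expected weight of the path is at least $(Ce^{\alpha b})^{-j}$. The tuples $(h_i)$ fill a set of measure $\gg e^{(\alpha-1)jb}$. Given $z^{(0)}$ and the path, $h_1$ is confined to a set of measure $\ll e^{-jb}$. Hence $\int\T^j1\,dz\gg e^{jb}e^{(\alpha-1)jb}(Ce^{\alpha b})^{-j}=C^{-j}$.
\end{proof}

\subsection{Spectrum and stability}
Embed a neighborhood of $Z_0$ isometrically in a closed $N$-manifold, with Sobolev spaces $H^s$ and norms $\|\cdot\|_s$ defined by the Laplacian. For $s>0$ the norm $\|\cdot\|_{-s}$ has a positive kernel, so it is monotone on positive measures. We write $|\nu|$ for the mass of a measure and $\bar\nu:=\nu/|\nu|$. Since $H^N\subset C^1$, we have $\|\nu\|_{-N}\ll|\nu|$. The next estimate is in the spirit of Tsujii's transversality method \cite{Tsu01}.

\begin{lemm}\label{lemm:ess}
For large $b$, the adjoint $\T^*$ has essential norm less than $c_0/8$ on each of $H^{-\kappa}$, $H^{-\kappa/2}$, and $H^\kappa$.
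\end{lemm}
\begin{proof}
Let $0<s\le\kappa$ and $U_\gamma\varphi(z):=\varphi(z^\gamma)$. We use the change of variables rule for pseudodifferential operators \cite[Section~18.1]{Hor85}. Modulo compact operators, $\T$ on $H^s$ is unitarily equivalent to $\sum_\gamma B_\gamma U_\gamma B_\gamma'$ on $L^2$. Here $B_\gamma'$ is multiplication by $p_\gamma(z^{\gamma^{-1}})^{1/2}$, and $B_\gamma$ has order zero and principal symbol $p_\gamma(z)^{1/2}(|\xi|/|\gamma_1^*\xi|)^s$. Covectors are identified with vectors by the Killing form.

The column $(B'_\gamma)$ has norm at most $1$ by (W), and the $U_\gamma$ preserve $L^2$ norms. The essential norm of the row $(B_\gamma)$ is at most the supremum of the length of its symbol, which is $\ll e^{-sb/2}$ by \eqref{eq:moment}. By duality this bounds $\T^*$ on $H^{-s}$. The same argument with arriving steps bounds $\T^*$ on $H^s$.
\end{proof}

By Lemma~\ref{lemm:growth}, the spectral radius $\lambda$ of $\T^*$ on $H^{-\kappa}$ is at least $c_0$. Let $\Pi\ne0$ be the finite-rank spectral projection for the eigenvalues of modulus $\lambda$. The resolvents on $H^\kappa$ and $H^{-\kappa}$ agree by analytic continuation, so $\Pi$ preserves the dense subspace $H^\kappa$. Its range is therefore contained in $H^\kappa\subset L^2$.

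\begin{lemm}\label{lemm:stab}
Let $\nu\ge0$ be a bounded function with $\Pi\nu\ne0$. There are $\theta\in(0,1/2)$ and $C_1$, depending on $b$ and $\nu$, with the following property. Let $\nu_0,\dots,\nu_J$ be nonnegative $L^2$ functions with $\|\nu_0-\nu\|_{-\kappa/2}\le\theta$ and
\[\nu_{j+1}=\T^*\nu_j+e_j-e_j',\qquad\|e_j\|_{-\kappa/2}\le\theta|\nu_j|,\qquad e_j'\ge0,\quad|e_j'|\le\theta|\nu_j|.\]
Then $|\nu_j|\ge C_1^{-1}(c_0/2)^{j-l}|\nu_l|$ for $l\le j$, and $\|\Pi\nu_j\|_{-\kappa}\ge C_1^{-1}|\nu_j|$.
\end{lemm}
\begin{proof}
Choose $\lambda/2<\lambda_2<\lambda_1<\lambda$ and an equivalent norm $\|\cdot\|$ on $H^{-\kappa}$ in which $\T^*$ multiplies norms by at least $\lambda_1$ on the range of $\Pi$ and by at most $\lambda_2$ on its kernel. Put $a_j:=\|\Pi\nu_j\|$. We show by induction that
\[\|(1-\Pi)\nu_j\|\le Ba_j,\qquad\|\nu_j\|_{-\kappa/2}\le B'a_j,\]
where $B$ and then $B'$ are chosen large. These bounds hold for $j=0$ if $\theta$ is small.

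Lemma~\ref{lemm:ess} and Ehrling's lemma give $\|\T^*\nu_j+e_j\|_{-\kappa/2}\le\frac{c_0}4\|\nu_j\|_{-\kappa/2}+C_b|\nu_j|$. Since $|\nu_j|\le C_bBa_j$, this is at most $\frac{c_0}2B'a_j$. By monotonicity, $\nu_{j+1}$ and $e_j'$ obey the same bound. Interpolating between $H^{-\kappa/2}$ and $H^{-N}$ gives $\|e_j-e_j'\|=o(1)a_j$ as $\theta\to0$. For small $\theta$ we obtain
\[a_{j+1}\ge(\lambda_1-o(1))a_j\ge\tfrac{c_0}2a_j,\qquad\|(1-\Pi)\nu_{j+1}\|\le(\lambda_2B+o(1))a_j\le Ba_{j+1}.\]
This closes the induction. The same interpolation, applied to $\nu_j$, shows that $a_j$ is comparable to $|\nu_j|$. Both conclusions follow.
\end{proof}

\subsection{Distance to non-generic configurations}
We use a Margulis function, as in \cite{EMM98,LMW22}. For an integer $q\ge1$, let $\mathcal H_q\subset G$ consist of the classes of integer matrices with determinant in $[1,e^q]$. Let $\operatorname{dist}_q(z)$ be the minimum of $1$ and of all $|V|$ such that $V\in\g$ and $z_i\exp(V)z_j^{-1}\in\mathcal H_q$ for some $i\ne j$. Put $u_q:=\operatorname{dist}_q^{-2\kappa}$. This is finite at generic points.

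\begin{lemm}\label{lemm:marg}
We have $\int_{Z_0}u_q\ll e^{2\kappa q}$. For large $b$, $\T u_q\le\frac{c_0}4u_q+C_be^{2\kappa q}$.
\end{lemm}
\begin{proof}
In a bounded part of $G$, distinct points of $\mathcal H_q$ are $\gg e^{-q}$ apart. This gives the first bound. The set $\mathcal H_q$ is bi-invariant under $\Gamma$, so a step replaces $V$ by $\gamma_1^*V$. If $|\gamma_1^*V|\le C_b^{-1}e^{-q}$, then $V$ is the unique shortest vector for its pair $(i,j)$ at $z$. Apply \eqref{eq:moment} to these shortest vectors.
\end{proof}

\section{A projection theorem}\label{sec:proj}
In this section we describe the measures on $\g\otimes\RR^m$ whose images under many evaluation maps $P\mapsto P(x)$ are as small as possible. We work with a sequence $\delta\to0$, and limits are taken along a nonprincipal ultrafilter. We write $X\lesssim Y$ for $X\le\delta^{-o(1)}Y$, and $\mathcal N_\rho$ for covering numbers, with $\mathcal N:=\mathcal N_\delta$.

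We use the Balog--Szemer\'edi--Gowers theorem, the Pl\"unnecke--Ruzsa inequalities, and Ruzsa's covering lemma, applied after rounding to $\delta\ZZ^m$ \cite{TV06}. We also use Bourgain's sum-product theorem \cite{Bou10} in the following form \cite[Theorem~5]{He19}. For $a,\eta>0$ there are $\eta'>0$ and an integer $j$ such that the following holds for small $\delta$. If $T\subset[-\delta^{-\eta'},\delta^{-\eta'}]$ and $\mathcal N_\rho(T)\ge\delta^{\eta'}\rho^{-a}$ for all $\rho\ge\delta$, then each point of $[0,\delta^\eta]$ is within $\delta$ of a number obtained from at most $j$ elements of $T\cup-T$ by additions and multiplications.

\begin{prop}\label{prop:proj}
Let $a>0$ and $u\ge0$. Let $\nu$ be a measure on a bounded subset of $\g\otimes\RR^m$ and $\omega$ a measure on $[0,1]$. Suppose that balls of radius $\rho\in[\delta,1]$ have $\nu$-mass $\lesssim\rho^{3u}$ and $\omega$-mass $\lesssim\rho^a$. Suppose that there are sets $Y_x\subset\RR^m$ with $\mathcal N(Y_x)\lesssim\delta^{-u}$ and
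\[(\nu\times\omega)\{(P,x):P(x)\in Y_x\}\gtrsim1.\]
Then $u$ is an integer, and there is a $u$-dimensional subspace $W\subset\RR^m$ such that the $\delta$-neighborhood of a translate of $\g\otimes W$ has $\nu$-mass $\gtrsim1$.
\end{prop}
\begin{proof}
\textbf{Step 1: three coordinates.} By H\"older's inequality and the bound on $\omega$, we can fix $x_1,x_2,x_3$ and a set $\mathcal E$ of pairs $(P,x)$, of mass $\gtrsim1$, with the following properties. The points $x_1,x_2,x_3,x$ are $\gtrsim1$ apart, $P(x_j)\in Y_{x_j}$, and $P(x)\in Y_x$. Let $y_j$ be $P(x_j)$ rounded to $\delta\ZZ^m$. Each $y_j$ takes $\lesssim\delta^{-u}$ values, and each triple of values has $\nu$-mass $\lesssim\delta^{3u}$. After discarding at most half of $\mathcal E$, each remaining value of $y_1$ carries $\mathcal E$-mass $\gtrsim\delta^u$. Lagrange interpolation gives
\begin{equation}\label{eq:lagr}
P(x)=\sum_{j=1}^3L_j(x)P(x_j),\qquad|L_j(x)|=\delta^{o(1)}.
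\end{equation}

\textbf{Step 2: an approximate group.} Write $A\sim B$ if $\mathcal N(A)$, $\mathcal N(B)$, and $\mathcal N(A-B)$ are all $\delta^{-u+o(1)}$. By Ruzsa's triangle inequality, this relation is transitive.

For $x$ in a set of $\omega$-mass $\gtrsim1$, the section of $\mathcal E$ over $x$ contains $\gtrsim\delta^{-3u}$ triples. Fix a popular value of $y_3$ and apply the Balog--Szemer\'edi--Gowers theorem to \eqref{eq:lagr}. We obtain sets $A_x$ and $B_x$ of values of $y_1$ and $y_2$ with $A_x\sim t(x)B_x$, where $t:=-L_2/L_1$. By Cauchy--Schwarz, there is $x_0$ such that $A_x\times B_x$ shares $\gtrsim\delta^{-2u}$ points with $A_{x_0}\times B_{x_0}$, for $x$ in a set of $\omega$-mass $\gtrsim1$. Let $A:=A_{x_0}$, and let $T$ be the set of the corresponding ratios $t(x)/t(x_0)$. Transitivity gives $A\sim A$ and $A\sim tA$ for all $t\in T$. Since $t(x)$ is a multiple of $(x-x_1)/(x-x_2)$, we have $\mathcal N_\rho(T)\gtrsim\rho^{-a}$ for $\rho\ge\delta$.

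Put $E:=A-A+B(0,\delta)$, so that $\mathcal N(E)\lesssim\delta^{-u}$. Call a set \emph{small} if $\lesssim1$ translates of $E$ cover it. By the Pl\"unnecke--Ruzsa inequalities and the covering lemma, $E+E$ is small, and $tE$ is small uniformly for $t\in T$. The property that $tE$ is small passes to sums, differences, and products of scalars $t$. Apply the sum-product theorem and let $\eta\to0$ slowly. We obtain a $\delta$-separated set $T'$ of $\gtrsim\delta^{-1}$ scalars $|t|\lesssim1$ for which $tE$ is uniformly small.

\textbf{Step 3: a box.} For each $t\in T'$, the set $tA$ is small, so $\gtrsim|A|^2$ pairs $(y,y')\in A^2$ satisfy $t(y-y')\in E+E$. By averaging, there are $y'$ and $A'\subset A$ with $|A'|\gtrsim|A|$ such that, for every $v\in A'-y'$, the set $T_v:=\{t\in T':tv\in E+E\}$ has $\gtrsim\delta^{-1}$ elements. By the covering lemma, $\lesssim1$ translates of $T_v-T_v+[-\delta,\delta]$ cover $[-1,1]$. Hence the segment $[-1,1]v$ is small.

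Among the vectors of $A'-y'$ and the coordinate vectors of length $\delta$, choose $v_1,\dots,v_m$ with determinant of largest modulus. By Cramer's rule, $\mathfrak B:=\sum_j[-1,1]v_j$ contains all of these vectors. It is also small. If its principal widths are $\delta^{a_j+o(1)}$, then $0\le a_j\le1$ and $\sum_j(1-a_j)\le u$.

\textbf{Step 4: the shape of the box.} The part of $\mathcal E$ with $y_1\in A'$ has mass $\gtrsim1$. Fix $x$ over which it has $\nu$-mass $\gtrsim1$, choose $P$ from this section according to $\nu$, and let $y_4$ be $P(x)$ rounded. Measure entropy in units of $\log(1/\delta)$ and pass to the limit. Each $y_j$ has entropy at most $u$, and any three have joint entropy at least $3u$. So any three are independent in the limit.

Tile $\RR^m$ by translates of $\mathfrak B$. The tile of $y_1$ has entropy zero. By \eqref{eq:lagr}, the tile of each of $y_2,y_3,y_4$ has entropy zero given the other two variables. By independence it has entropy zero. Thus $(y_1,y_2,y_3)$ lies in one triple of tiles for a set of $P$ of $\nu$-mass $\gtrsim1$.

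This set is covered by $\lesssim\delta^{-3\sum(1/2-a_j)_+}$ balls of radius $\delta^{1/2}$, each of mass $\lesssim\delta^{3u/2}$. Therefore $\sum(1-2a_j)_+\ge u\ge\sum(1-a_j)$. This forces every $a_j$ to be $0$ or $1$, with exactly $u$ of them equal to $0$. Take for $W$ the span of the long axes of $\mathfrak B$.
\end{proof}

\section{The dimension of a surviving cloud}\label{sec:entropy}
A \emph{cloud} is a nonzero finitely supported measure on $Z_0$. Embed $Z_0$ smoothly in a Euclidean space. A \emph{cell of level $\ell$} is its intersection with a dyadic cube of side $2^{-\lceil\ell/\log2\rceil}$. The following proposition says that a lower bound on dimension at earlier times and nearby scales improves itself.

\begin{prop}\label{prop:core}
Let $b$ be sufficiently large, $\ell$ sufficiently large in terms of $b$, and $0\le\beta\le N-\varepsilon$. Put $J:=\lceil\ell/\sqrt b\rceil$. Let $\mu_0,\dots,\mu_J$ be clouds with $\mu_{j+1}\le\T^*\mu_j$ such that
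\begin{enumerate}[label=(\roman*)]
\item $|\mu_J|\ge e^{-\sqrt\ell}(c_0/2)^{J-j}|\mu_j|$,
\item every cell of level $q$ has $\bar\mu_j$-mass at most $2e^{-(\beta-1/b)q}$,
\item $\bar\mu_j\{\operatorname{dist}_q\le e^{-2q}\}\le e^{-\kappa q}$,
\end{enumerate}
for all $j<J$ and all integers $q\in[\ell/b,b\ell]$. Then the cells of level $\ell$ with $\bar\mu_J$-mass greater than $e^{-\beta\ell}$ have total $\bar\mu_J$-mass at most $e^{-\sqrt\ell}$.
\end{prop}

The proof, by contradiction, takes the rest of this section.

\subsection{Random paths}
Take a sequence of counterexamples with $b\to\infty$ and with $\ell$ as large as we wish in terms of $b$. Limits are again taken along an ultrafilter, and $\beta$ now denotes the limit exponent. Put $r:=e^{-\ell}$, and write $X\lesssim Y$ for $X\le r^{-o(1)}Y$.

Write $\mu_{j+1}=\varphi_{j+1}\T^*\mu_j$ with $0\le\varphi_{j+1}\le1$. Give each path of length $J$ the product of its weight, the $\mu_0$-mass of its start, and the values of the $\varphi_j$ along it. Restrict to the paths ending in the cells named in the conclusion, and normalize. For real $t\le0$, let $z(t)$ be the position $\lceil|t|\ell/b\rceil$ steps before the end, and let $\bar\mu(t)$ be the normalized cloud at that time.

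Given $t<t+h\le0$, we write $z:=z(t)$ and $z':=z(t+h)$. We write $\bg$ for the path between them, $\gamma$ for the product of its steps, and $x:=\gamma_1(0)$. There are $o(\ell)$ steps, so $\rho(\gamma_i)=r^{h+o(1)}$. By (i) and (W), the joint law satisfies
\begin{equation}\label{eq:dom}
\PP(z,\bg)\lesssim\bar\mu(t)(z)\,p(z,\bg).
\end{equation}
In particular, $\PP(\bg\mid z)\lesssim p(z,\bg)$ for $z$ outside a set of probability $o(1)$.

Let $[y]_\sigma$ denote the dyadic cell of side $\asymp r^\sigma$ containing $y$. Let $\HH$ be the limit of Shannon entropy divided by $\ell$. Every variable whose entropy we take has $r^{-O(1)}$ values, so events of probability $o(1)$ do not affect $\HH$. We say that $X$ \emph{determines} $Y$ if $\HH(Y\mid X)=0$, and we understand independence in the same limiting sense. We will use the following immediate fact.
\begin{itemize}
\item[(F)] Suppose that $X$ takes $\lesssim r^{-e}$ values given $Y$, and that $\HH(X\mid Y)=e$. Then for each $\eta>0$, any $Y$-dependent set of $\lesssim r^{-e+\eta}$ values has probability $o(1)$.
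\end{itemize}
Put $f_t(\sigma):=\HH([z(t)]_\sigma)$. The endpoint $z(0)$ lies in $\lesssim r^{-\beta}$ cells of level $\ell$. With (ii) and \eqref{eq:dom}, this gives
\begin{equation}\label{eq:touch}
f_t(\sigma)\ge\beta\sigma\quad(t<0,\ \sigma>0),\qquad f_0(1)\le\beta.
\end{equation}
To \emph{refine} means to condition on an event of probability $\gtrsim1$. This preserves \eqref{eq:dom} and \eqref{eq:touch}, and hence everything deduced from them below.

Define $\tilde p(z,\bg)$ by adding $e^{-b}/|\Delta_b|$ to the weight of every step. Then (W) still holds up to a factor $2$. Iterating it, and pulling an interval back at each step, we find that the paths of duration $h$ from or to a given point have total $\tilde p$-weight $\lesssim1$, and that
\begin{equation}\label{eq:frost}
\sum_{\bg:\,x\in I}\tilde p(z,\bg)\lesssim|I|^{\alpha/4}\qquad\text{for intervals $I$ with }|I|\ge r^h.
\end{equation}
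Let $\sigma>h$ and $c\in[z]_\sigma$. By \eqref{eq:pull}, the trajectories of $z$ and $c$ along $\bg$ stay $\lesssim r^{\sigma-h}$ apart, so $p(z,\bg)\le\tilde p(c,\bg)$. The same comparison holds for the trajectory ending at any point of $[z']_\sigma$.

\begin{lemm}\label{lemm:balance}
For $\sigma>h$, we have $\HH(\bg\mid[z']_\sigma)\le\HH(\bg\mid z)=\HH(\bg\mid[z]_\sigma)$.
\end{lemm}
\begin{proof}
Let $e$ be the limit of $\ell^{-1}\mathbb E[-\log p(z,\bg)]$. By \eqref{eq:dom} and the nonnegativity of relative entropy, $\HH(\bg\mid z)\ge e$. Gibbs' inequality, applied with the weights $\tilde p$ at one point of each cell, gives $\HH(\bg\mid[z]_\sigma)\le e$ and $\HH(\bg\mid[z']_\sigma)\le e$.
\end{proof}

\subsection{A mean value inequality}
In each cell choose a value $c$ of $z$, and write $z=c\exp P_\sigma$ on $[z]_\sigma$. Put $L:=(\bg,[z']_\sigma)$. By \eqref{eq:pull}, two outcomes $z$ and $z\exp V$ with the same $L$ satisfy
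\begin{equation}\label{eq:leaf}
|V(x)|\lesssim r^{\sigma+h},\qquad|V'(x)|\lesssim r^\sigma,\qquad|V''|\lesssim r^{\sigma-h}.
\end{equation}

\begin{lemm}\label{lemm:box}
If $h<\tau\le\sigma\le2\tau$, then $\HH(L)-\HH(\bg\mid z)\le f_{t+h}(\sigma)$ and
\begin{align*}
\HH(L,[z]_\tau)-\HH(\bg\mid z)&\ge\tfrac13f_t(\tau)+\tfrac23f_t(\sigma)+\HH\bigl([P_\sigma(x)]_{\sigma+h}\mid[z]_\sigma,\bg\bigr)\\
&\ge\tfrac13\bigl(f_t(\tau)+f_t(\sigma)+f_t(\sigma+h)\bigr).
\end{align*}
\end{lemm}
\begin{proof}
The first assertion follows from Lemma~\ref{lemm:balance}. Take three copies of $\bg$ that are conditionally independent given $z$, with points $x_1,x_2,x_3$. By \eqref{eq:frost} these points are $\gtrsim1$ apart with probability $1-o(1)$. By Lemma~\ref{lemm:balance} and subadditivity, the triple of paths is independent of $z$ given $[z]_\tau$, and also given $[z]_\sigma$.

A polynomial $P$ is determined by the three values $P(x_j)$. In the basis $(X-x_j)^2$, the pair $(P(x_j),P'(x_j))$ determines the two coordinates other than the $j$th. Subadditivity and Shearer's inequality therefore give
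\begin{align*}
\HH\bigl([P_\sigma(x)]_{\sigma+h}\mid[z]_\sigma,\bg\bigr)&\ge\tfrac13\bigl(f_t(\sigma+h)-f_t(\sigma)\bigr),\\
\HH\bigl([P_\tau(x),P_\tau'(x)]_\sigma\mid[z]_\tau,\bg\bigr)&\ge\tfrac23\bigl(f_t(\sigma)-f_t(\tau)\bigr).
\end{align*}
Now use \eqref{eq:leaf} and $\log(\exp P\exp V)=P+V+O(|P||V|)$. The first variable above is determined by $(L,[z]_\sigma)$. The second is determined by $(L,[z]_\tau)$, and also by $([z]_\sigma,\bg)$. The chain rule completes the proof.
\end{proof}

\begin{lemm}\label{lemm:prop}
If $f_{t_0}(\sigma_0)\le\beta\sigma_0$, then $f_t(\sigma)=\beta\sigma$ whenever $\sigma>0$ and $t<t_0-|\sigma-\sigma_0|$. For $i\ne j$ and $\eta>0$, the same holds with $f$ replaced by
\[F_t(\sigma):=\HH\bigl([z]_\sigma,[z_iz_j^{-1}]_{\sigma+\eta}\bigr).\]
\end{lemm}
\begin{proof}
By \eqref{eq:leaf}, $L$ determines $[z]_{\sigma-h}$. For $h<\sigma/2$, Lemma~\ref{lemm:box} thus gives
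\[f_{t+h}(\sigma)\ge\tfrac13\bigl(f_t(\sigma-h)+f_t(\sigma)+f_t(\sigma+h)\bigr).\]
If the left side is at most $\beta\sigma$, then \eqref{eq:touch} is an equality at all three points on the right. Iteration proves the first assertion.

For $F$, give $\RR^m$ the norm $\max_l|v_l|+r^{-\eta}|v_i-v_j|$ and use it for rounding. The cells defining $F_t(\sigma)$ correspond, up to bounded multiplicity, to displacements of norm $O(r^\sigma)$. This norm is submultiplicative, so the Campbell--Hausdorff estimate holds uniformly. Formula \eqref{eq:pull} acts only on the factor $\g$. Hence the proof of Lemma~\ref{lemm:box} applies unchanged, and $F\ge f$ supplies the lower bound.
\end{proof}

\subsection{A closing lemma}
\begin{lemm}\label{lemm:closing}
For $t<0$, $\eta>0$, and $i\ne j$, we have $\HH([z(t)_iz(t)_j^{-1}]_\eta)>0$.
\end{lemm}
\begin{proof}
Otherwise one cell has probability $\gtrsim1$. Let $C$ be a large constant, $h:=\eta/(4C)$, and $q:=\lceil Ch\ell\rceil$. By \eqref{eq:dom} and (iii), there is a value $z$ of $z(t-h)$ with $\operatorname{dist}_q(z)>e^{-2q}$ from which paths of total weight $\gtrsim1$ end in that cell. Fix one of them, with product $\gamma^0$. By \eqref{eq:frost}, we may discard those whose point $x$ is within $r^{\alpha h/8}$ of $\gamma_1^0(0)$.

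The point $\gamma_j(0)$ is $\lesssim r^h$ from $z_jx$, and $z_j$ is bi-Lipschitz on the projective line. So the remaining paths have $|\gamma_j(0)-\gamma_j^0(0)|\gtrsim r^{\alpha h/8}$. By \eqref{eq:frost} again, they yield $\gtrsim r^{-\alpha h/4}$ distinct elements $v:=\gamma_j(\gamma_j^0)^{-1}$, each of norm $\lesssim r^{-h}$.

Suppose that these elements all commute. They then lie in a cyclic subgroup of $\Gamma$, which must be parabolic because there are so many. Thus $v=\pm(1+lM)$, with $l\in\ZZ$ and a fixed nonzero nilpotent integer matrix $M$. Since $M\gamma_j=\pm M\gamma_j^0$ has norm $\lesssim r^{-h/2}/|l|$, the matrix $M$ maps both $(\gamma_j(0),1)$ and $(\gamma_j^0(0),1)$ to vectors of length $\lesssim1/|l|$. As $\|M\|\ge1$, this gives $|l|\lesssim r^{-\alpha h/8}$, which leaves too few elements.

So two of them, $v$ and $\tilde v$, do not commute. Let $u$ and $\tilde u$ be the corresponding elements $\gamma_i(\gamma_i^0)^{-1}$, and let $g:=z_iz_j^{-1}$. With suitable signs, the linear map $\Phi(X):=(uX-Xv,\tilde uX-X\tilde v)$ on $2\times2$ matrices satisfies $|\Phi(g)|\lesssim r^{\eta-h}$. It has integer coefficients $\lesssim r^{-h}$, so its nonzero singular values are at least $r^{O(h)}$. Hence $g$ is within $r^{\eta-O(h)}$ of some $X_0\in\ker\Phi$, which is invertible.

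For $X\in\ker\Phi$, the matrix $X_0^{-1}X$ commutes with $v$ and $\tilde v$, so it is scalar. The kernel is therefore a line, spanned by an integer matrix with entries at most $r^{-O(h)}$. For large $C$ this gives $\operatorname{dist}_q(z)\le e^{-2q}$, a contradiction.
\end{proof}

\subsection{Linear structure}
From now on $t=-10$. By \eqref{eq:touch} and Lemma~\ref{lemm:prop}, $f_{t+h}(\sigma)=\beta\sigma$ for $0\le h\le2$ and $\sigma\le4$.

\begin{lemm}\label{lemm:linear}
We have $\beta=3d$ for an integer $d<m$. After refinement, there is a $d$-dimensional subspace $W\subset\RR^m$, depending only on $[z]_1$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\sigma\in\{1,2\}$ and two outcomes $z$ and $z\exp V$ have the same $[z]_\sigma$, then $V\in\g\otimes W+O(r^{\sigma+1/7})$.
\item With probability $1-o(1)$, the multiplication map $W\times W\to\RR^m/W$ has norm $\gtrsim1$.
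\end{enumerate}
\end{lemm}
\begin{proof}
Let $\sigma\in\{1,\frac76,\dots,2\}$ and $h=\sigma/3$. Lemma~\ref{lemm:box} with $\tau=\sigma-h$ gives $\HH([P_\sigma(x)]_{\sigma+h}\mid[z]_\sigma,\bg)\le\beta h/3$. Apply Markov's inequality to the information function. After refinement, $[P_\sigma(x)]_{\sigma+h}$ takes $\lesssim r^{-\beta h/3}$ values given $([z]_\sigma,\bg)$.

Each cell $[z]_\sigma$ has probability $\lesssim r^{\beta\sigma}$, and $f_t(\sigma)=\beta\sigma$. So, outside a set of probability $o(1)$, the cells have probability $\gtrsim r^{\beta\sigma}$, and $\PP(\bg\mid z)\lesssim\tilde p(c,\bg)$ on at least half of their mass. In such a cell, apply Proposition~\ref{prop:proj} with $\delta=r^h$. Take for $\nu$ the conditional law of $r^{-\sigma}P_\sigma$, and for $\omega$ the image of $\tilde p(c,\cdot)$ under $\bg\mapsto x$. If several paths have the same $x$, use the list of values that captures the most $\nu$-mass. The hypotheses hold by (ii), \eqref{eq:dom}, and \eqref{eq:frost}.

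Thus $\beta=3d$ for an integer $d$, and $d<m$ because $\beta<N$. The conclusion is uniform over the cells, as one sees by applying it to a worst cell. Refining for each of the seven scales, we obtain subspaces $W_\sigma$, depending on $[z]_\sigma$, such that displacements within $[z]_\sigma$ lie in $\g\otimes W_\sigma+O(r^{4\sigma/3})$.

Let $\sigma':=\sigma+1/6\le2$. Given $[z]_{\sigma'}$, the variable $[z]_{4\sigma/3}$ has entropy $e:=3d(4\sigma/3-\sigma')$ and takes $\lesssim r^{-e}$ values. If $W_\sigma$ and $W_{\sigma'}$ are at distance at least $r^\eta$ with $\eta<1/6$, it takes $\lesssim r^{-e+1/6-\eta}$ values. By (F), this has probability $o(1)$. One more refinement gives (a) with $W:=W_1$.

We claim that, with probability $1-o(1)$, each functional $v_i-v_j$ with $i\ne j$ has norm $\gtrsim1$ on $W$. Otherwise we can refine so that one of them always has norm at most $r^\eta$, for some $\eta\in(0,1/7)$. By (a), $[z]_1$ then determines $[z_iz_j^{-1}]_{1+\eta}$, so $F_{-10}(1)=\beta$. Lemma~\ref{lemm:prop} gives $F_{-12}(\sigma)=\beta\sigma$ for all small $\sigma$. Letting $\sigma\to0$ contradicts Lemma~\ref{lemm:closing}.

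Hence there is a unit vector $v\in W$ whose coordinates $0=v_1,v_2,\dots,v_n$ are $\gtrsim1$ apart. By Vandermonde's formula, $|\det(v,v^2,\dots,v^m)|\gtrsim1$. If the map in (b) has norm $\zeta$, then all these powers lie within $O(\zeta)$ of the proper subspace $W$. So the determinant is $O(\zeta)$, which proves (b).
\end{proof}

\subsection{Commutators and the proof of Proposition~\ref{prop:core}}\label{subsec:comm}
We show that the two parts of Lemma~\ref{lemm:linear} are incompatible. Form $L$ with $h=8/7$ and $\sigma=15/7$. Lemma~\ref{lemm:box} with $\tau=2$ gives
\begin{equation}\label{eq:full}
\HH([z]_2\mid L)\ge d(2+\sigma+\sigma+h)-3d\sigma=d.
\end{equation}
Take three copies $L_1,L_2,L_3$ that are conditionally independent given $z$. Let $x_a$ be the point $x$ of the $a$th copy, rounded to precision $r$, and put $\mathcal B:=([z]_1,x_1,x_2,x_3)$.

Each $x_a$ is independent of $z$ given $[z]_1$. Indeed, Lemma~\ref{lemm:balance} applies to the initial path of duration $1-\eta$, this path determines $x_a$ up to entropy $\eta$, and $\eta>0$ is arbitrary. Conditioning on $\mathcal B$ in place of $[z]_1$ therefore does not change the entropy of any $[z]_{\sigma'}$. Since $L_a$ determines $[z]_1$ and $x_a$, \eqref{eq:full} also gives $\HH([z]_2\mid L_a,\mathcal B)\ge d$.

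With probability $1-o(1)$, the $x_a$ are $\gtrsim1$ apart. Put $e_a:=(X-x_a)^2$ and write $P:=P_1=\sum_ae_a\otimes\mathbf v_a$, where $\mathbf v_a\in\RR^m$ and $|\mathbf v_a|\lesssim r$. Let $c_{ab}$ be the $e_3$-coordinate of $[e_a,e_b]$. We have $[e_2,e_1]=\pm2(x_1-x_2)(X-x_1)(X-x_2)$, so $|c_{21}|=r^{o(1)}$. In the next paragraph, error terms are up to factors $r^{-o(1)}$.

Consider two outcomes $z$ and $z\exp V$ with the same $(L_1,\mathcal B)$. By \eqref{eq:leaf}, $V=(X-x)^2\otimes v+O(r^{15/7})$ with $|v|\lesssim r$. By Lemma~\ref{lemm:linear}(a), $v\in W+O(r^{8/7})$. Since $|x-x_1|\le r$, we get
\[V=e_1\otimes v+\tilde V,\qquad\tilde V=O(r^2),\qquad\tilde V\in\g\otimes W+O(r^{15/7}).\]
The coordinate $P$ changes by $V+\frac12[P,V]+O(r^3)$. Thus $\mathbf v_1$ changes by $v+O(r^2)$, while $\mathbf v_2$ and $\mathbf v_3$ change by $O(r^2)$. Modulo $W$, the vector $\mathbf v_3$ changes by $\frac12v(c_{21}\mathbf v_2+c_{31}\mathbf v_3)+O(r^{15/7})$. So $(L_1,\mathcal B)$ determines $[\mathbf v_2]_2$, $[\mathbf v_3]_2$, and $[Y_1]_{15/7}$, where
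\[Y_1:=\mathbf v_3-\tfrac12\mathbf v_1(c_{21}\mathbf v_2+c_{31}\mathbf v_3)\bmod W.\]
Likewise $(L_2,\mathcal B)$ determines $[\mathbf v_1]_2$, $[\mathbf v_3]_2$, and $[Y_2]_{15/7}$, where
\[Y_2:=\mathbf v_3-\tfrac12\mathbf v_2(c_{12}\mathbf v_1+c_{32}\mathbf v_3)\bmod W.\]
Finally, $(L_3,\mathcal B)$ determines $[\mathbf v_1]_2$ and $[\mathbf v_2]_2$.

Condition on $\mathcal B$ for the rest of the proof. Each $[\mathbf v_a]_2$ has entropy at least $d$ given the other two, and their joint entropy is $3d$. They are therefore independent, each with entropy $d$. By Lemma~\ref{lemm:linear}(a), $[z]_2$ determines $[Y_1]_{15/7}$. Hence
\[\HH\bigl([Y_1]_{15/7}\mid[\mathbf v_2]_2,[\mathbf v_3]_2\bigr)\le\HH\bigl([z]_2\mid[\mathbf v_2]_2,[\mathbf v_3]_2\bigr)-\HH([z]_2\mid L_1)\le0.\]
The analogous statement holds for $Y_2$. Subtracting $Y_1$ from $Y_2$ and dividing by $c_{21}$, we obtain
\[\mathbf v_1\mathbf v_2\equiv\Phi+\Psi\pmod W,\]
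where $[\Phi]_{15/7}$ is determined by $([\mathbf v_2]_2,[\mathbf v_3]_2)$ and $[\Psi]_{15/7}$ by $([\mathbf v_1]_2,[\mathbf v_3]_2)$.

Take a second outcome, marked with a tilde, that is conditionally independent of the first given $([\mathbf v_1]_2,[\mathbf v_3]_2,[\Psi]_{15/7})$. Then $[\mathbf v_1]_2$, $[\mathbf v_2]_2$, $[\tilde{\mathbf v}_2]_2$, $[\mathbf v_3]_2$ are independent. The terms $\Psi$ cancel to the required precision, so the last three of these variables determine
\begin{equation}\label{eq:prod}
[\mathbf v_1(\mathbf v_2-\tilde{\mathbf v}_2)\bmod W]_{15/7}.
\end{equation}

By Lemma~\ref{lemm:linear}(a), each $\mathbf v_a$ is $\lesssim r^{8/7}$ from $W$, so $[\mathbf v_a]_{8/7}$ takes $\lesssim r^{-d/7}$ values. The three have joint entropy $3d/7$, so each has entropy $d/7$. By (F) and independence, each of our four vectors has probability $o(1)$ of lying in $\lesssim1$ slabs of $W$ of width $r^{1+\eta}$ chosen in terms of the other three, for any $\eta\in(0,1/7)$.

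Apply this to $\tilde{\mathbf v}_2$ and use Lemma~\ref{lemm:linear}(b). With probability $1-o(1)$, multiplication by $\mathbf v_2-\tilde{\mathbf v}_2$ has norm $\gtrsim r$ as a map $W\to\RR^m/W$. Since \eqref{eq:prod} is determined by the other three variables, $\mathbf v_1$ lies with probability $1-o(1)$ in $\lesssim1$ such slabs of width $\lesssim r^{8/7}$. This contradiction proves Proposition~\ref{prop:core}.\qed

\section{Stable intersections}\label{sec:stable}
Fix $b$ large. Let $\mS^+$ be the set of starting points of infinite paths in $Z_0$, and $\mS^-$ the set of endpoints of backward infinite paths in $Z_0$. The \emph{descendants} of $z$ are the configurations $z^\gamma$ with $\gamma\in\Delta$. Let $Y(z)$ be the closure of the set of descendants.

The operator $\T^*$ is invertible on the range of $\Pi$, so the functions in this range vanish almost everywhere off $\mS^-$. Likewise, the functions in the range of the adjoint $\Pi^*$, which lie in $H^\kappa$, vanish almost everywhere off $\mS^+$.

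\subsection{Clouds that survive forever}
\begin{prop}\label{prop:survive}
Let $\nu$ be a bounded probability density on $Z_0$ with $\Pi\nu\ne0$. Let $B$ be a set of generic configurations whose closure contains the support of $\nu$. Then $Y(z)\cap\mS^+$ has positive volume for some $z\in B$.
\end{prop}
\begin{proof}
Take $\theta$ and $C_1$ from Lemma~\ref{lemm:stab}. Let $\ell_1$ be large in terms of $b$ and $\nu$. Put $\ell_2:=\lceil e^{b^2}\ell_1\rceil$, $\delta:=e^{-\ell_2}$, and $\Lambda_0:=e^{b^2}\ell_2$. Let $\mathsf S$ be right convolution with a smooth probability bump of radius $\delta$. Constants $C_\nu$ below may depend on $b$ and $\nu$, but not on $\ell_1$.

\textbf{Step 1: the initial cloud.} Take a large random sample from $\nu$ and move each point slightly into $B$. Since $\T^*1\le1$, this gives a probability cloud $\mu_0$ on $B$ with $\|\mathsf S\mu_0-\nu\|_{-\kappa/2}\le\theta$ and
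\begin{equation}\label{eq:init}
(\T^*)^j\mu_0(\mathcal C)\le C_\nu e^{-N\ell},\qquad\mu_0(u_q)\le C_\nu e^{2\kappa q}
\end{equation}
for all $j\le\Lambda_0$, all cells $\mathcal C$ of integer level $\ell\le\Lambda_0$, and all $q\le b\Lambda_0$. By genericity, $\mu_0(u_q)$ is finite for every $q$. Choose $j(q)\ge0$ with $\mu_0(u_q)\le2^{j(q)}$.

Let $\Lambda_j\to\infty$ be obtained from $\Lambda_0$ by doubling at very sparse times. We require that it double at most once in any interval $[j-\Lambda_j,j]$. Whenever $\Lambda_j>\Lambda_0$, we also require $j-\Lambda_j\ge j(q)$ for all $q\le b\Lambda_j$.

\textbf{Step 2: pruning.} Put
\[\beta(j,\ell):=(N-\varepsilon)\min\bigl\{1,\ b^{-2}\log_+(\ell/\ell_1),\ b^{-2}\log_+(\Lambda_j/\ell)\bigr\}.\]
Given $\mu_{j-1}$, let $\mu_j':=\T^*\mu_{j-1}$. Obtain $\mu_j$ by deleting every cell, of any integer level $\ell$, whose $\mu_j'$-mass exceeds $e^{-\beta(j,\ell)\ell}|\mu_j'|$. Only levels $\ell_1<\ell<\Lambda_j$ can occur. We prove by induction that at most a proportion $\theta$ of the mass is deleted. Assume this before time $j$.

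For $l<j$, cells of level $\ell_2$ have $\bar\mu_l$-mass at most $2\delta^{N-\varepsilon}$. So $e_l:=\mathsf S\T^*\mu_l-\T^*\mathsf S\mu_l$ has density at most $C_b\delta^{-\varepsilon}|\mu_l|$ in modulus. Testing against $C^1$ functions gives $\|e_l\|_{-N}\le C_b\delta|\mu_l|$. By interpolation,
\[\|e_l\|_{-\kappa/2}\le C_b\delta^{\kappa/(2N)-\varepsilon}|\mu_l|=C_b\delta^\varepsilon|\mu_l|\le\theta|\mu_l|.\]
Thus Lemma~\ref{lemm:stab} applies to $\mathsf S\mu_0,\dots,\mathsf S\mu_{j-1},\mathsf S\mu_j'$, with the smoothed deleted parts as the $e_l'$. Its mass bounds and Lemma~\ref{lemm:marg} give
\begin{equation}\label{eq:dioph}
\bar\mu_l(u_q)\le C_\nu\bigl(2^{-l}\mu_0(u_q)+e^{2\kappa q}\bigr)\qquad(l<j).
\end{equation}

Fix $\ell\in(\ell_1,\Lambda_j)$ and let $J:=\lceil\ell/\sqrt b\rceil$. If $j<J$, then $\Lambda_j=\Lambda_0$. By \eqref{eq:init}, cells of level $\ell$ have $\bar\mu_j'$-mass at most $C_\nu(2/c_0)^Je^{-N\ell}\le e^{-(N-\varepsilon)\ell}$, so none is deleted.

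If $j\ge J$, apply Proposition~\ref{prop:core} to $\mu_{j-J},\dots,\mu_{j-1},\mu_j'$ with $\beta=\beta(j,\ell)$. Hypothesis (i) follows from Lemma~\ref{lemm:stab}. Hypothesis (ii) follows from the earlier pruning and \eqref{eq:init}, because the exponent varies by at most $Nb^{-2}\log(2b)\le1/b$ over the relevant times and levels. Hypothesis (iii) follows from \eqref{eq:dioph}, the choices in Step~1, and Markov's inequality. The deleted proportion is therefore at most $\sum_{\ell>\ell_1}e^{-\sqrt\ell}\le\theta$. This completes the induction.

\textbf{Step 3: the limit.} Let $\mu$ be a weak limit point of $\bar\mu_j$. It is supported on the union $Y$ of the finitely many sets $Y(z)$, $z\in\operatorname{supp}\mu_0$. Since $\Lambda_j\to\infty$, balls of radius $\rho\le\delta$ have $\mu$-mass $\ll\rho^{N-\varepsilon}$. The kernel of $\|\cdot\|_{-\kappa/2}^2$ has a singularity of order $N-\kappa$, and $\varepsilon<\kappa$. So both $\mu$ and $\mathsf S\mu$ have $H^{-\kappa/2}$ norm $\ll\delta^{-\varepsilon}$. Interpolation gives $\|\mu-\mathsf S\mu\|_{-\kappa}\ll\delta^\varepsilon$. Lemma~\ref{lemm:stab} gives $\|\Pi\mathsf S\mu\|_{-\kappa}\ge1/C_1$, so $\Pi\mu\ne0$.

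The measures $(\T^*)^j\mu$ are supported on $Y$. Normalized in $H^{-\kappa}$, they accumulate at a nonzero function $\nu_\infty$ in the range of $\Pi$, also supported on $Y$. Choose $\varphi$ in the range of $\Pi^*$ with $\int\varphi\nu_\infty\ne0$. The integrand vanishes almost everywhere off $Y\cap\mS^+$, so this set has positive volume.
\end{proof}

\subsection{Leaves}
For nonzero vectors $v_1,\dots,v_n\in\RR^2$, the set $\{z\in Z:z_iv_1=\pm v_i\text{ for all }i\}$ is called the \emph{leaf} of $(v_i)$. It is unchanged by a common scaling of the vectors. An element $\gamma\in\Gamma^n$ maps it to the leaf of $(\gamma_i^{-1}v_i)$. Equivalently, the leaves are the sets $z\exp(e\otimes\RR^m)$ with $e\in\g$ nonzero and nilpotent.

\begin{lemm}\label{lemm:leaves}
\begin{enumerate}[label=(\roman*)]
\item If $Y(z)\cap\mS^+$ has positive volume, then $Y(z)$ contains a leaf.
\item The descendants of any leaf accumulate at every point of $\mS^-$.
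\end{enumerate}
\end{lemm}
\begin{proof}
(i) By Fubini's theorem, there is $y\in Y(z)\cap\mS^+$ such that $0$ is a density point of $\{v\in\RR^m:y\exp(1\otimes v)\in Y(z)\}$. Let $\gamma$ run through the partial products of an infinite path from $y$ in $Z_0$. Then $y^\gamma$ is bounded, and $\gamma_1^*1$ is nilpotent with norm tending to infinity. Along a subsequence, $y^\gamma\to y_\infty$ and $\gamma_1^*1/|\gamma_1^*1|\to e$. The set $Y(z)$ is closed and contains its descendants, so \eqref{eq:pull} and density give $y_\infty\exp(e\otimes\RR^m)\subset Y(z)$.

(ii) We first recall why each $\Gamma_{A_i}$ contains two elements with multiplicatively independent leading eigenvalues. Otherwise all leading eigenvalues are powers of one quadratic unit. Take distinct generators $g$ and $h$; they have no common eigenvector. Let $\lambda$ be the leading eigenvalue of $g$, and $c,c'$ the diagonal entries of $h$ in an eigenbasis of $g$. The leading eigenvalue $\lambda_j$ of $g^jh$ satisfies $\lambda_j+\lambda_j^{-1}=c\lambda^j+c'\lambda^{-j}$. The ratio $\lambda_j/\lambda^j$ is a power of the unit and tends to $c\ne0$, so it eventually equals $c$. Then $cc'=1$, so $h$ is triangular, a contradiction.

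Now let $y\in\mS^-$. There are $\gamma\in\Delta$ with all $\rho(\gamma_i)\to0$ and $y^{\gamma^{-1}}$ bounded. Along a subsequence, $\gamma_i^{-1}o$ and the interval $\gamma_i^{-1}[-\infty,-1]$ converge to a point $\xi_i$. By \eqref{eq:limit}, $y$ lies on the leaf of some vectors $v_i'$ with directions $\xi_i$.

Let $(v_i)$ define the given leaf. For each $i$, take $g,h\in\Gamma_{A_i}$ with independent eigenvalues $\lambda_g,\lambda_h$, labeled so that $v_i$ is not contracted by $h^{-1}$. Fix $\gamma$ far along the sequence. As $j,l\to\infty$, the vector $\gamma_i^{-1}g^{-j}h^{-l}v_i$ has direction close to $\xi_i$ and length $(c+o(1))\lambda_g^j\lambda_h^l$, with $c>0$. By independence, for every large $T$ we can make this vector, divided by $T$, close to $\pm v_i'$. Use the same $T$ for all $i$. The resulting descendant leaf passes close to $y$.
\end{proof}

\subsection{Inserting words and the proof of Theorem~\ref{thm:stable}}\label{subsec:insertion}
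\begin{prop}\label{prop:U}
There is a nonempty bounded open set $U\subset Z$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Every leaf has a descendant that meets $U$.
\item Let $z\in U$ be generic, and let $W_{i,j}$, for $1\le i\le n$ and $j\ge1$, be nonempty words of even length. Then there are numbers
\[x_i=[0;u_{i,1},W_{i,1},u_{i,2},W_{i,2},\dots]\]
with $z_ix_1=x_i$, where each $u_{i,j}$ is a possibly empty concatenation of words of $A_i$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $B$ be the set of generic $z$ for which $Y(z)$ contains no leaf. By Proposition~\ref{prop:survive} and Lemma~\ref{lemm:leaves}(i), $\Pi$ annihilates every bounded density supported on $\overline B\cap Z_0$. Hence it annihilates every $L^2$ function supported there. But $\Pi$ fixes a nonzero $L^2$ function supported on $\mS^-$. So there is a bounded open set $U$, disjoint from $\overline B$, that meets $\mS^-$. Lemma~\ref{lemm:leaves}(ii) gives (i).

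Let $z\in U$ be generic and $\omega\in\Gamma^n$. The set $Y(z)$ contains a leaf, and the image of this leaf under $\omega$ has a descendant meeting $U$. Since $U$ is open, $z^{\gamma\omega\tilde\gamma}\in U$ for some $\gamma,\tilde\gamma\in\Delta$. This configuration is again generic. Repeat with $\omega=(M_{W_{i,j}})_i$ for $j=1,2,\dots$, and apply \eqref{eq:limit}. This gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
We may assume that $K_i=K(A_i)$ with $A_i$ uniform. Take $W_{i,j}\in A_i$ in Proposition~\ref{prop:U}(ii). Then $\bigcap_iz_i^{-1}K_i\ne\emptyset$ for generic $z\in U$. Generic points are dense and the condition is closed, so it holds on all of $U$. This proves the first assertion. The condition also holds on the open set of $z$ with a descendant in $U$, and this set meets every leaf.

For the second assertion, we may assume that the words of $A_i$ end in a common digit $c$. Then $M_cK_i$ is also the Gauss--Cantor set of a uniform alphabet, and $M_c$ reverses orientation. So for either sign of $\lambda_i$ we can write $\lambda_iK_i=g_iK_i'$, with $g_i\in G$ and $K_i'$ given by a uniform alphabet. As $(s_i)$ varies, the configurations $z_i(x):=g_i^{-1}(g_1x+s_1-s_i)$ fill a leaf. Apply the previous paragraph to the $K_i'$.
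\end{proof}

\begin{prop}\label{prop:insert}
Let $g_1,\dots,g_n\in G$ satisfy $g_ig_j^{-1}\notin\PGL(2,\QQ)$ for $i\ne j$. Let $I$ be a nonempty open interval, and let $W_{i,j}$ be nonempty words of even length. Then there is $x\in I$ such that the expansion of each $g_ix$ ends with a sequence $u_{i,1}W_{i,1}u_{i,2}W_{i,2}\cdots$ as in Proposition~\ref{prop:U}.
\end{prop}
\begin{proof}
By Ratner's theorem \cite{Rat91}, the closure of the orbit of $\Gamma^n(g_i)_i$ under the diagonal copy of $G$ is a finite-volume orbit of a connected group containing the diagonal. If this group is proper, it has two equal coordinates $i\ne j$. Then $g_i^{-1}\Gamma g_i\cap g_j^{-1}\Gamma g_j$ is a lattice, so $g_ig_j^{-1}\in\PGL(2,\QQ)$. Hence the orbit is dense in $\Gamma^n\backslash G^n$.

For a dense orbit, Shah's theorem \cite{Sha96} says that the expanding translates of any horocycle segment equidistribute. Thus there are $\gamma_i\in\Gamma$ and a map $h(y)=x_0+e^{-t}y$, with $x_0$ in the middle third of $I$ and $t$ arbitrarily large, with the following property. The elements $h_i:=\gamma_i^{-1}g_ih$ have $h_1$ close to the identity and $z:=(h_ih_1^{-1})_i\in U$. (We may assume that $I$ is bounded.) The configuration $z$ is generic. Take $x_i$ from Proposition~\ref{prop:U}(ii) and put $x:=hh_1^{-1}x_1$. Then $x\in I$ for large $t$, and $g_ix=\gamma_ix_i$ has the same tail as $x_i$.
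\end{proof}

\section{Simultaneous Hall rays and the dimension of equality sets}
We now choose the inserted words. We use Hall's theorem $C_4+C_4=[\sqrt2-1,4(\sqrt2-1)]$ \cite{Hal47}. The control of convergents modulo $Q$ is a simple form of the steering in \cite{Ts26b}.

\begin{lemm}\label{lemm:words}
Let $t\ge6$, let $Q\ge1$ be an integer, and let $A$ be a uniform alphabet of height less than $t$ with $\dim_HK(A)>2/3$. There are nonempty words $W_j$ of even length with the following property. If the expansion of $y$ ends with $u_1W_1u_2W_2\cdots$, where the $u_j$ are concatenations of words of $A$, then $k((y+l)/Q)=Qt$ for every $l\in\ZZ$.
\end{lemm}
\begin{proof}
Appending the digit $1$ multiplies the length of a continued fraction cylinder by at most $1/2$. Appending any other digit multiplies it by at most $1/5$. Since $2^{-2/3}+5^{-2/3}<1$, some prefix $w$ of the expansions in $K(A)$ can be continued by three different digits. Let $a$ be the middle one. Then $[a;1,1,\dots]$ lies between two admissible continuations of $w$. The reversed alphabet gives a suffix $\tilde w$ and a digit $\tilde a$ with the analogous property on the left.

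Let $u$ be a concatenation of words of $A$, and consider $\cdots11\,\tilde a\tilde wuwa\,11\cdots$. The value at any position from $\tilde a$ to $a$ is a monotone function of each of the numbers $[a;1,1,\dots]$ and $[\tilde a;1,1,\dots]$. It is therefore at most the height of $A$.

By Hall's theorem, $t=c_0+[0;c_1,c_2,\dots]+[0;c_{-1},c_{-2},\dots]$ for digits $c_0\ge5$ and $c_i\le4$, $i\ne0$. The matrices $M_1$ and $M_2$ generate $\GL(2,\ZZ)$, so words in the digits $1,2$ represent every element of its image modulo $Q$. Form a word $B_j$ from copies of $c_{-j}\cdots c_j$, each preceded by a word in $1,2$. Choose these words so that the matrices of the prefixes of $B_j$ ending just before a digit $c_0$ run through this whole image. Put $W_j:=wa1^jB_j1^j\tilde a\tilde w$, with one more digit $1$ if parity requires it.

In the expansion of $y$, the values at the digits $c_0$ tend to $t$. The values at digits at most $4$ are less than $6$. All other values are at most the height of $A$ plus $o(1)$. So $k(y)=t$, which implies $k((y+l)/Q)\le Qt$.

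For each $l$ and $j$, some digit $c_0$ in $W_j$ is preceded by a convergent $p/q$ with $(p,q)\equiv(-l,1)\pmod Q$. Then $(p+lq)/Q$ is an integer, and its quotient by $q$ approximates $(y+l)/Q$ with error $|y-p/q|/Q$. Hence $k((y+l)/Q)\ge Qt$.
\end{proof}

\begin{prop}\label{prop:lower}
Let $n\ge1$, and let $g_1,\dots,g_n\in G$ satisfy $g_ig_j^{-1}\notin\PGL(2,\QQ)$ for $i\ne j$. Let $I$ be a nonempty open interval and $\alpha:=1-\sum_i(1-D(t_i))>0$. Then $\{x\in I:k(g_ix)<t_i\text{ for all }i\}$ has dimension at least $\alpha$. If all $t_i\ge6$ and the $Q_i$ are positive integers, then so does
\[\{x\in I:k((g_ix+l)/Q_i)=Q_it_i\text{ for all }i\text{ and all }l\in\ZZ\}.\]
\end{prop}
\begin{proof}
Let $E$ be either set. Choose uniform alphabets $A_i$ of height less than $t_i$ whose dimensions $d_i$ are close to $D(t_i)$. If $t_i\ge6$, we can take $d_i>2/3$, because $D(6)\ge\dim_HC_4>0.78$ \cite{Jen04}. Choose one more uniform alphabet $A_{n+1}$ whose dimension $d_{n+1}$ is slightly larger than $\sum_{i\le n}(1-d_i)$.

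For all but countably many $s$, Proposition~\ref{prop:insert} applies to these $n+1$ alphabets with $g_{n+1}x:=x+s$. Insert words of $A_{n+1}$ in the last coordinate. In the other coordinates, insert words of $A_i$ for the first set and the words of Lemma~\ref{lemm:words} for the second. We obtain $x\in E$ with $x+s\in\Gamma K(A_{n+1})$.

Thus $\Gamma K(A_{n+1})-E$ has countable complement in $\RR$. The set $\Gamma K(A_{n+1})$ has packing dimension $d_{n+1}$. The product inequality for dimensions gives $\dim_HE\ge1-d_{n+1}$, and this can be made arbitrarily close to $\alpha$.
\end{proof}

\begin{prop}\label{prop:upper}
Assertion (iii) of Theorem~\ref{thm:main} holds.
\end{prop}
\begin{proof}
Fix rationals $t_i<t_i'$. Call a long block of fixed length \emph{allowed} if its digits are at most $t_i'$ and its central value is less than $(t_i+t_i')/2$. If $k(y)\le t_i$, then some tail of $y$ contains only allowed blocks. The numbers with only allowed blocks form a finite graph-directed set on which $k<t_i'$. Its upper box dimension equals its Hausdorff dimension \cite{MU03}, so it is at most $D(t_i')$. Hence $\{k\le t_i\}$ is covered by countably many bounded sets of upper box dimension at most $D(t_i')$.

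Choose one such set $F_i$ for each $i$, and put $\alpha':=1-\sum_i(1-D(t_i'))$. Let $(s_i)$ be uniform in a cube. The expected number of dyadic intervals of length $\rho$ that meet every $F_i-s_i$ is at most $\rho^{-\alpha'-o(1)}$. By the Borel--Cantelli lemma, almost surely $\bigcap_i(F_i-s_i)$ has dimension at most $\alpha'$ if $\alpha'\ge0$ and is empty if $\alpha'<0$. There are only countably many choices, and $D$ is continuous. The assertion follows for all real $t_i$ at once.
\end{proof}

\section{Intersections of translates of $\BA(\delta)$}
An irrational number $x$ belongs to $\BA(\delta)$ if $|x-p/q|\ge\delta/q^2$ for all but finitely many reduced fractions $p/q$. Tseng \cite[Theorem~1.13]{Ts26a} showed that any $n$ translates of $\BA(\delta)$ have dense intersection when $\delta<3^{1-n}/18$. For irrational differences we obtain the optimal range of $\delta$, apart from its endpoint.

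\begin{theo}\label{thm:baddelta}
Let $\delta>0$ and $\alpha:=1-n(1-D(1/\delta))$.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha>0$ and $s_1,\dots,s_n$ have irrational differences, then $\bigcap_i(\BA(\delta)+s_i)$ has dimension at least $\alpha$ in every nonempty open interval.
\item For almost every $(s_i)$, this intersection has dimension exactly $\alpha$ if $\alpha>0$ and is empty if $\alpha<0$.
\end{enumerate}
For $n\ge7$, the critical value of $\delta$ is $1/\Ft(n)\sim\pi^2/(6n)$.
\end{theo}
\begin{proof}
Apply Theorem~\ref{thm:main} and the inclusions $\{k<1/\delta\}\subset\BA(\delta)\subset\{k\le1/\delta\}$.
\end{proof}

\end{document}
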